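\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\FS}{\mathrm{FS}}
\DeclareMathOperator{\rk}{rk}
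\DeclareMathOperator{\pr}{pr}

\title{A Chow theorem for period spaces without tameness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We algebraize closed Griffiths transverse analytic subvarieties of arithmetic quotients of period domains without assuming definability, a growth condition, or a parametrization by an algebraic variety. We show that such a subvariety is quasi-projective if its dimension exceeds the rational rank, unless it contains germs of small codimension, arbitrarily far out, along which the variation has a fixed part. For simple groups of rational rank at most two, we show that Zariski dense monodromy suffices in place of the condition on germs. In both cases every meromorphic function on the subvariety is rational, which gives a GAGA theorem with no tameness hypothesis. We also bound the dimension of closed Stein transverse subvarieties by the rational rank.
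\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a connected polarized period domain whose generic Mumford--Tate group has adjoint group $\G$, and let $\Gamma\subset\G(\Q)\cap\G(\R)^+$ be a neat arithmetic lattice. We call an analytic subvariety of $\Gamma\backslash\Omega$ \emph{horizontal} if its regular locus satisfies Griffiths transversality. The basic examples are the \emph{period images}, that is, the closures of images of period maps of algebraic varieties. Bakker, Brunebarbe and Tsimerman \cite{BBT} proved the conjecture of Griffiths that period images are quasi-projective, although $\Gamma\backslash\Omega$ is usually not algebraic.

Their proof starts from an algebraic source, which makes the period map definable in an o-minimal structure, and definability then plays the part that compactness plays in the theorems of Chow and Serre. We ask how much of this input is needed: when is an \emph{arbitrary} closed horizontal subvariety algebraic?

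There are two visible obstructions, both illustrated (up to level structure) in the moduli spaces $\cA_g$ of abelian varieties. First, $\cA_1^g=\C^g$ has many transcendental subvarieties. This suggests requiring the dimension to exceed
\[r:=\rk_\Q\G .\]
Second, the product of a transcendental curve in $\cA_1^2$ with $\cA_{g-2}$ has large dimension. It is swept out by hypersurfaces on which part of the Hodge structure is constant. We show that some splitting of this kind is present in every transcendental example of dimension greater than $r$.

To make this precise, fix a $\Gamma$-stable lattice $\fg_\Z$ in the Lie algebra of $\G$. For a maximal rational parabolic subgroup $Q$ with nilradical $\fu_Q$, let $v_Q$ generate $\det(\fu_Q\cap\fg_\Z)$. Each $x\in\Omega$ decomposes $v_Q$ into Hodge components $v_Q^a(x)$ of type $(a,-a)$. For a proper rational parabolic $P$, let $k(P)\in\{1,\dots,r\}$ be the number of maximal ones containing it, and put
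\[N_P(x)=\{y\in\Omega:\ v_Q^a(y)=v_Q^a(x)\text{ for all $a$ and all }Q\supset P\}.\]
Since $v_Q$ is real, this set is cut out by the holomorphic conditions $v_Q^a(x)\in F^a_y$.

\begin{defn}
Let $Y\subset\Gamma\backslash\Omega$ be horizontal of pure dimension $n$, with preimage $\widetilde Y\subset\Omega$. A point of $Y$ is \emph{degenerate} if, for a lift $x$ and some $P$,
\[\dim_x\bigl(\widetilde Y\cap N_P(x)\bigr)\ge n-k(P).\]
\end{defn}

Thus a degenerate point lies on a germ of codimension at most $k(P)$ along which the flag of $P$ belongs to the fixed part.

\begin{thm}\label{main}
Let $Y\subset\Gamma\backslash\Omega$ be an irreducible closed horizontal analytic subvariety of dimension $n>r$. Assume one of the following:
\begin{itemize}
\item[(a)] the degenerate points of $Y$ lie in a compact set;
\item[(b)] $\G$ is $\Q$-simple, $r\le2$, and the image of $\pi_1(Y_\reg)\to\Gamma$ is Zariski dense in $\G$.
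\end{itemize}
Then
\begin{enumerate}
\item $Y$ is a period image, so it is quasi-projective with ample Griffiths bundle;
\item every meromorphic function on $Y$ is rational.
\end{enumerate}
\end{thm}

The theorem applies in particular to images of proper period maps from arbitrary connected complex manifolds. We do not assume that $Y$ has finite volume, finitely many ends, or finitely generated monodromy.

The statement has content even for Shimura varieties. There the Remmert--Stein theorem algebraizes $Y$ once $n$ exceeds the dimension of the Baily--Borel boundary. For a hermitian form of signature $(2,q)$, $q\geq 2$, over an imaginary quadratic field this requires $n\ge q$, whereas (b) requires $n\ge3$. For $\cA_g$ it requires $n>g(g-1)/2$, whereas (a) gives the following.

\begin{cor}\label{siegel}
Let $Y$ be an irreducible closed analytic subvariety of dimension greater than $g$ in a neat level cover of $\cA_g$. If $Y$ is not algebraic, then for some $1\le k\le g$ it contains a germ of codimension at most $k$ along which the real variation of weight one has a constant summand of rank at least $2k$.
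\end{cor}

Part (2) of the theorem is of interest even when $Y$ is known to be algebraic. It lets us delete the word ``definable'' from several consequences of the o-minimal GAGA theorem of \cite{BBT}.

\begin{cor}\label{gaga}
Let $Y$ be as in Theorem \ref{main}. Every holomorphic map from $Y$ to an algebraic variety is algebraic. In particular, holomorphic sections and holomorphic subbundles of algebraic vector bundles on $Y$ are algebraic.
\end{cor}

The method also gives a bound that needs neither (a) nor (b). It is attained by $\cA_1^g$ in $\cA_g$.

\begin{thm}\label{stein}
A closed horizontal Stein subvariety of $\Gamma\backslash\Omega$ has dimension at most $r$.
\end{thm}

We expect (b) to suffice without the condition $r\le2$, but we have not proved this. We also prove no algebraization result in dimension at most $r$.

The proof of Theorem \ref{main} goes through pseudoconcavity. The logarithms of the Hodge norms of the $v_Q$ are plurisubharmonic on horizontal varieties. Bounding them from below cuts out a compact set $K\subset Y$ with at most $r$ faces through any point. When $n>r$, a complex direction remains along the faces, and $K$ is weakly concave in that direction.

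The difficulty is that the concavity is only weak. At nondegenerate points we overcome this with curves in Segre varieties. At corners where $r$ faces meet we use an integral identity, which needs strict concavity only at a general point, and we deduce the latter from the monodromy. In rank two a further argument handles the open faces. Siegel's method and $L^2$ estimates then embed a dense open subset of $Y$ in a projective variety on which the flat connection is rational. Finally we continue the period map to a Zariski open subset of this variety, and apply \cite[Theorem 1.1]{BBT}.

\subsection{Previous results}
Andreotti and Grauert \cite{AG} proved that $\cA_g$ is pseudoconcave for $g\ge 2$, and Borel \cite{BorelPC} extended this to a wide class of arithmetic quotients of bounded symmetric domains. Those results concern the ambient variety. The passage from pseudoconcavity to algebraic dependence is due to Andreotti \cite{And}, following Siegel. Its combination with $L^2$ estimates to compactify complete K\"ahler manifolds is the method of Siu--Yau \cite{SY} and Nadel--Tsuji \cite{NT}, and \S\ref{sec:functions} follows them. Sommese \cite{Som} applied $L^2$ methods to period images.

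Among later results on period images, Bakker--Filipazzi--Mauri--Tsimerman \cite{BFMT} construct Baily--Borel compactifications, and Liu--Shen \cite{LS} give a proof of the theorem of \cite{BBT} without o-minimality. Both assume an algebraic source. The definable Chow theorem is due to Peterzil--Starchenko \cite{PS}. Theorem \ref{stein} may be compared with the result of Grushevsky--Mondello--Salvati Manni--Tsimerman \cite{GMST} that Hodge generic \emph{compact} subvarieties of $\cA_g$ have dimension less than $g$.

Our compact sets are smoothings of the polyhedra of Leuzinger \cite{Leu}. The use of Segre varieties to locate complex germs in real analytic sets goes back to Diederich--Forn{\ae}ss \cite{DF}.

\subsection{Outline}
Section \ref{sec:norms} studies the Hodge norms of the $v_Q$ and constructs $K$. Section \ref{sec:concave} proves pseudoconcavity, and \S\ref{sec:alg} deduces Theorem \ref{main}. The remaining statements are proved in \S\ref{sec:app}.

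\subsection{Notation}
Parabolic subgroups are proper and rational unless we say otherwise. We write $|\cdot|_x$ for the Hodge norm at $x$ on tensor constructions of $\fg$, and $\check\Omega$ for the compact dual. The Griffiths bundle is $L=\bigotimes_a\det F^a\fg$. Its curvature form $\omega$ is invariant and positive definite on horizontal vectors \cite[Proposition 7.15]{Gr}. We abbreviate plurisubharmonic to psh.

Throughout, $Y$ is irreducible, closed and horizontal of dimension $n$. We fix a resolution $\pi:X\to Y$ which is an isomorphism over $Y_\reg$ and a finite sequence of blow-ups over each relatively compact open set. We also fix a hermitian form $\eta>0$ on $X$ and a connected component $\widetilde X$ of $X\times_{\Gamma\backslash\Omega}\Omega$. Pullbacks of functions and forms keep their names.

\section{Hodge norms of parabolic subgroups}\label{sec:norms}

For $Q$ maximal, let $\rho_Q(x)=\log|v_Q|_x^2$, a real analytic function on $\Omega$. Put $\alpha_Q=dd^c\rho_Q$ on $\widetilde X$, and $\alpha_P=\sum_{Q\supset P}\alpha_Q$.

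\subsection{The Levi form}
Near $p\in\Omega$, write $\rho_Q(x)=R(x,\bar x)$ with $R$ holomorphic, and set
\[g_{Q,p}(x)=R(x,\bar p)-R(p,\bar p).\]
The zero set of this holomorphic function is the Segre variety of $\rho_Q$ at $p$.

\begin{lemma}\label{levi}
\begin{enumerate}
\item The form $\alpha_P$ is semipositive. Its kernel consists of the tangent vectors whose image in $\fg^{-1,1}$ lies in $\fp_\C$.
\item Let $\gamma$ be a germ of a horizontal holomorphic curve with $\gamma(0)=p$ and $g_{Q,p}\circ\gamma=0$. Then either $\gamma$ lies in $N_Q(p)$ and $\rho_Q\circ\gamma$ is constant, or
\[\rho_Q(\gamma(z))=\rho_Q(p)+c|z|^{2e}+O(|z|^{2e+1})\]
with $c>0$ and $e\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a horizontal curve, write the flat connection as $D'+D''+\theta\,dz+\theta^*d\bar z$. Here $D$ is the unitary connection on the Hodge bundles, $\theta\in\fg^{-1,1}$ is the Higgs field, and $D''\theta=0$. The flat vector $v=v_Q$ satisfies $D'v=-\theta v$ and $D''v=-\theta^*v$, where we omit $dz$ and $d\bar z$. Hence
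\[\partial_z|v|^2=-2\langle\theta v,v\rangle,\qquad
\partial_z\partial_{\bar z}|v|^2=2|\theta v|^2+2|\theta^*v|^2 .\]
As $v$ is real, $\theta^*v=\overline{\theta v}$. With $s=\theta v\wedge v$ we obtain
\begin{equation}\label{eq:levi}
\partial_z\partial_{\bar z}\rho_Q=4|s|^2/|v|^4 .
\end{equation}
The stabilizer of the line through $v_Q$ is $Q$, and $P$ is the intersection of the $Q\supset P$. This gives (1).

For (2), suppose first that $s\equiv0$. Since $\theta$ is nilpotent, $\theta v=\theta^*v=0$. Then every Hodge component of $v$ is flat, which is the first alternative.

Otherwise, note that $\theta v$ and $\theta^*v$ are multiples of $v$ up to $O(|s|)$. Therefore
\[D''s=-\theta\theta^*v\wedge v-\theta v\wedge\theta^*v=O(|s|).\]
It follows that the lowest homogeneous term in the Taylor series of $s$ is holomorphic, so it is a nonzero vector times $z^{e-1}$ for some $e\geq 1$. The hypothesis on $\gamma$ says that the series of $\rho_Q\circ\gamma$ has no terms $z^j$ or $\bar z^j$ with $j>0$. Its other nonconstant terms are determined by \eqref{eq:levi}, and we get the second alternative.
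\end{proof}

\subsection{The generic rank}

\begin{prop}\label{rank}
Suppose that $\G$ is $\Q$-simple and that $Y$ has Zariski dense monodromy. Then for every $P$, the form $\alpha_P$ has rank at least $\min(n,k(P)+1)$ outside a proper real analytic subset of $\widetilde X$.
\end{prop}

\begin{proof}
Put $k=k(P)$, and let $\fa\subset\fg^{-1,1}$ be the tangent space at a point of $\widetilde X$ over $Y_\reg$. Let $c$ be the maximal dimension of the image of $\fa$ in $\fg_\C/\fp'$, as $\fp'$ runs over the complex flag variety $\G/P$. By density, the maximum is attained at a monodromy translate of $\fp$. So $\alpha_P$ has rank $c$ somewhere on the connected manifold $\widetilde X$, by Lemma \ref{levi}. It is thus enough to rule out the case $c\le k$, $c<n$.

\medskip\noindent\emph{Step 1. Reduction to a maximal parabolic.}
Choose a $\G(\R)$-conjugate $\fp'$ which is general in $\G/P$, and a nonzero $\theta\in\fa\cap\fp'$. The spaces $\fa\cap\fp''$ form a vector bundle for $\fp''$ near $\fp'$. Differentiating a local section through $\theta$ gives
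\begin{equation}\label{eq:bracket}
[\theta,\fg_\C]\subset\fa+\fp' .
\end{equation}
The Weil operator is a Cartan involution acting on $\theta$ by $-1$, so $\theta$ lies in a real Levi factor of $\fp'$. After conjugating, we may take $\fp'=\fp_\C$ to be standard and $\theta$ to be a nonzero nilpotent element of its standard Levi factor $\fl$.

Choose a simple factor $\fl_1$ of $\fl$ to which $\theta$ projects nontrivially. It corresponds to a subdiagram of a component $\Delta$ of the absolute Dynkin diagram. Let $\beta_1,\dots,\beta_k$ be the simple rational roots defining $P$. Because $\G$ is $\Q$-simple, each $\beta_j$ is the restriction of a node of $\Delta$. Choose such a node at minimal distance $d_j$ from $\fl_1$, and let $\mu_j$ be the sum of the nodes outside $\fl_1$ on the path to it.

Then $\mu_j$ is a root which is not orthogonal to $\fl_1$. Hence $\theta$ acts nontrivially on the $\fl$-submodule of $\fg_\C/\fp_\C$ generated by the root space of $-\mu_j$. On the split center of the Levi factor, $\mu_j$ involves $\beta_j$ and otherwise only those $\beta_i$ with $d_i<d_j$. So these $k$ submodules have distinct weights, and $\theta$ has rank at least $k$ on $\fg_\C/\fp_\C$.

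By \eqref{eq:bracket} we have $c=k$, and the image of $\fa$ is spanned by one vector in each of the $k$ submodules. Take $j$ with $d_j$ maximal, and let $Q\supset P$ correspond to $\beta_j$. Only one of the $k$ vectors survives in $\fg_\C/\fq_\C$. As $\fp'$ was general, the vector fields on $\G/Q$ defined by $\fa$ are everywhere proportional. Note that $\dim\fa=n\ge2$.

\medskip\noindent\emph{Step 2. Proportional vector fields.}
Write $\G/Q=\prod_sG_s/Q_s$ over the simple complex factors of $\G$. Each $Q_s$ is proper. If every projection of $\fa$ to a factor had dimension at most one, two of these projections would be independent, and $\fa$ would have rank at least two at a general point. So some projection contains a pencil of nilpotent elements, spanned by $\theta_1$ and $\theta_2$.

Let $R\supset Q_s$ be any maximal complex parabolic of $G_s$. On $G_s/R$ the ratio of $\theta_1$ and $\theta_2$ is a nonconstant rational function. Thus a general member of the pencil vanishes on a divisor, which is ample because the Picard number is one. A projective manifold with a nonzero vector field vanishing on an ample divisor is a projective space \cite{Wahl}. Hence $G_s/R=\PP^N$, the group $G_s$ is $\mathrm{PSL}_{N+1}$ or $\mathrm{PSp}_{N+1}$, and the pencil consists of matrices of rank one. We have $N\ge2$, since $\mathfrak{sl}_2$ contains no pencil of nilpotents.

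A pencil of rank one matrices has either a common image or a common kernel, and not both. Proportionality on $\PP^N$ forces a common image. This is impossible in the symplectic case, where a rank one element is determined up to a scalar by its image. In the linear case the real form of $G_s$ is unitary, since its Cartan involution is inner. The type of the real parabolic $Q_s$ is then stable under the diagram involution. So we can also take $G_s/R$ to be the dual projective space, and this forces a common kernel, a contradiction.
\end{proof}

\subsection{An exhaustion}\label{sec:exh}
In this subsection we assume $r\ge1$. Fix a minimal parabolic with simple roots $\beta_1,\dots,\beta_r$ and standard maximal parabolics $Q_1,\dots,Q_r$. Let $\chi_i$ be the weight of $v_{Q_i}$, so that $\langle\chi_i,\beta_j^\vee\rangle=n_i\delta_{ij}$ with $n_i>0$. Define $H_0$ by $\beta_j(H_0)=1$ for all $j$. For $Q$ of type $i$, meaning conjugate to $Q_i$, put
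\[b_Q=-\rho_Q/2\chi_i(H_0),\qquad\text{and let}\qquad b=\max_Qb_Q .\]
Locally on $\Omega$ only finitely many $b_Q$ exceed a given bound. So $b$ is continuous, and it descends to $\Gamma\backslash\Omega$.

\begin{lemma}[cf.\ \cite{Leu}]\label{reduction}
The sublevel sets of $b$ in $\Gamma\backslash\Omega$ are compact. There is $t_0$ such that, if $b(x)\ge t_0$, then the $Q$ with $b_Q(x)\ge b(x)-2$ contain a common minimal parabolic.
\end{lemma}

\begin{proof}
By reduction theory \cite[\S\S12--15]{BorelAG}, there is a finite set $\Xi\subset\G(\Q)$ with the following property. For every $x$ there are $g\in\Gamma \Xi$ and $H$ in the Lie algebra of the split torus such that $\beta_j(H)\ge-O(1)$ for all $j$ and $|v|_x\asymp\|e^{-H}g^{-1}v\|$, for a fixed norm $\|\cdot\|$. Moreover, $x$ stays in a compact set modulo $\Gamma$ when $H$ is bounded.

For $Q=gQ_ig^{-1}$ we get
\[\chi_i(H_0)\,b_Q(x)=\chi_i(H)+O(1).\]
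An upper bound on $b$ therefore bounds $H$, which proves the first claim.

Let $Q$ be any other parabolic of type $i$. By the Bruhat decomposition, $g^{-1}v_Q$ has a nonzero component of weight $w\chi_i$, for some Weyl group element $w$ with $w\chi_i\ne\chi_i$. This component is bounded below, since $g^{-1}v_Q$ lies in a fixed lattice. The weight $\chi_i-w\chi_i-n_i\beta_i$ is a nonnegative combination of simple roots, so
\begin{equation}\label{eq:other}
\chi_i(H_0)\,b_Q(x)\le\chi_i(H)-n_i\beta_i(H)+O(1).
\end{equation}
Now let $t=b(x)$, and suppose $b_Q(x)\ge t-2$ for some $Q$ of type $i$. Then $\chi_i(H-tH_0)\ge-O(1)$, while $\chi_j(H-tH_0)\le O(1)$ for all $j$. In the basis $(\chi_j)$, the root $\beta_i$ has a positive $i$th coefficient and its other coefficients are nonpositive. Hence $\beta_i(H)\ge t-O(1)$. For large $t$, \eqref{eq:other} forces $Q=gQ_ig^{-1}$.
\end{proof}

Fix $\tau\ge t_0+1$ such that $b<\tau$ somewhere on $Y$. Let $f$ be smooth and zero on $(-\infty,0]$, with $f'>0$ on $(0,\infty)$ and $f(1)=1$. For $0<c<1$ put
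\[\Phi=\sum_Qf(b_Q-\tau),\qquad K=\{y\in Y:\Phi(y)\le c\}.\]
The function $\Phi$ is smooth on $\Gamma\backslash\Omega$, the set $\{\Phi\le1\}$ is compact, and $K$ has nonempty interior in $Y$. Call $Q$ \emph{active} at a point of $\{\Phi<1\}$ if $b_Q>\tau$ at a chosen lift. By Lemma \ref{reduction}, the active $Q$, if there are any, are exactly those containing some parabolic $P$.

Let $U_i\subset\Gamma\backslash\Omega$ be the open set where $b<\tau+1$ and $b_Q>\tau-1$ for some $Q$ of type $i$. This $Q$ is unique, so it defines a real analytic function $b_i$ on $U_i$ and a semipositive form $\alpha_i=-dd^cb_i$ on the preimage of $U_i$ in $X$.

\begin{lemma}\label{curve}
Let $\gamma$ be a germ of a holomorphic curve in $Y$ with $\gamma(0)=p$ and $\Phi(p)<1$. Suppose $g_{Q,p}\circ\gamma=0$ for all active $Q$. Then $\Phi(\gamma(z))\le\Phi(p)+O(|z|^N)$ for every $N$. If $\gamma$ does not lie in $N_Q(p)$ for some active $Q$, then $\Phi(\gamma(z))<\Phi(p)$ for small $z\ne0$.
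\end{lemma}

\begin{proof}
The inactive terms of $\Phi$ vanish to infinite order at $p$. By Lemma \ref{levi}, each active term is either constant along $\gamma$ or decreases by $c'|z|^{2e}+O(|z|^{2e+1})$ with $c'>0$.
\end{proof}

\section{Pseudoconcavity}\label{sec:concave}

\subsection{Main statement}
If $r=0$ then $Y$ is compact, and we put $\Phi=0$ and $K=Y$. In general, let $W=\{\Phi<1\}\subset X$, a relatively compact open set. Let $\cP$ be the set of quasi-psh functions $u$ on $W$ such that
\[e^u\text{ is continuous},\qquad dd^cu\ge-\eta,\qquad u\le0\text{ on }\pi^{-1}(K).\]

\begin{defn}
A point $p\in K$ is \emph{absorbed} if the functions in $\cP$ are uniformly bounded above on some neighborhood of $\pi^{-1}(p)$.
\end{defn}

\begin{thm}\label{concave}
Under the hypotheses of Theorem \ref{main}, one can choose $\tau$ and $c$ so that every point of $K$ is absorbed.
\end{thm}

Points with $\Phi<c$ are clearly absorbed. The next three subsections treat the points with $\Phi=c$, and we assume $n>r\ge1$ throughout. We will use the following form of the mean value inequality.

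\begin{lemma}\label{mean}
Let $h\ge0$ be a nonzero real analytic function on a coordinate ball $B\subset W$. If $\int_B\max(u,0)\,h$ is bounded uniformly in $u\in\cP$, then $\cP$ is uniformly bounded above on compact subsets of $B$.
\end{lemma}

\begin{proof}
After shrinking $B$, the function $v=\max(u,0)+C|z|^2$ is subharmonic, and $h^{-q/(1-q)}$ is integrable for small $q>0$. H\"older's inequality bounds $\int_Bv^q$. For nonnegative subharmonic functions and any $q>0$, this integral bounds $v^q$ on compact subsets, by the Hardy--Littlewood inequality \cite[\S9, Lemma 2]{FS}, whose proof uses only the sub-mean value property.
\end{proof}

\subsection{Nondegenerate points}

\begin{prop}\label{local}
Let $p\in Y$ satisfy $\Phi(p)=c$, let $P$ be the intersection of the active parabolics, and put $k=k(P)$. If $\dim_p(\widetilde Y\cap N_P(p))<n-k$, then $p$ is absorbed.
\end{prop}

\begin{proof}
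Work in a small coordinate ball $B\subset\Omega$ centered at $p$. Over $B$ there is an effective exceptional divisor $E$ with $-E$ relatively ample. Hence there is a function $\varphi\le0$ on $\pi^{-1}(B)$, smooth except for logarithmic poles along $E$, with $dd^c\varphi\ge\eta$. For $u\in\cP$, the function $u+\varphi$ is psh and is nonpositive over $K\cap B$.

We claim that $u+\varphi\le0$ over a neighborhood of $p$ independent of $u$. This suffices by Lemma \ref{mean}, as $\varphi$ is locally integrable. If the claim fails, there are $u_\nu\in\cP$ and $q_\nu\to p$ with $(u_\nu+\varphi)(q_\nu)>0$. This is an open condition, so we may take the $q_\nu$ to be general points of one local irreducible component $Y'$ of $Y$.

Choose $n-k-1$ linear forms whose common zero set meets $\widetilde Y\cap N_P(p)$ only at $p$, locally. Together with the $k$ functions $g_{Q,p}$ they define a holomorphic map $h$ on $Y'$ of generic rank at most $n-1$. Adjoining coordinate functions if necessary, we make the generic rank equal to $n-1$.

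The fiber $C_\nu$ of $h$ through the general point $q_\nu$ is then a curve. These curves belong to a subanalytic family, so their areas in a smaller ball are bounded. By Bishop's compactness theorem \cite{Bishop}, a subsequence converges to an analytic set $C\subset h^{-1}(0)$ of pure dimension one containing $p$.

No branch of $C$ at $p$ lies in $N_P(p)$. By Lemma \ref{curve}, there is a small sphere $S$ about $p$ with $\Phi<c$ on $C\cap S$. So $C_\nu\cap S\subset K$ for large $\nu$. The normalization of the component of $C_\nu$ through $q_\nu$ lifts to $X$. The maximum principle on it gives $(u_\nu+\varphi)(q_\nu)\le0$, a contradiction.
\end{proof}

\subsection{The deepest corners}
The next statement allows $p$ to be degenerate.

\begin{prop}\label{corner}
Suppose that $\G$ is $\Q$-simple and that $Y$ has Zariski dense monodromy. If $\Phi(p)=c$ and $r$ parabolics are active at $p$, then $p$ is absorbed.
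\end{prop}

\begin{proof}
Over $U_1\cap\dots\cap U_r$, put $\sigma_i=b_i(p)-b_i$, so that $dd^c\sigma_i=\alpha_i$. There $\Phi=\sum_if(b_i-\tau)$. For small $\delta>0$, the set $\{|\sigma_i|\le\delta\text{ for all }i\}$ is a compact subset of $W$.

Let $0<\delta'\ll\delta$. Let $\kappa$ be smooth and zero on $(-\infty,-\delta']$, with $\kappa',\kappa''>0$ elsewhere. Consider the positive $(n-1,n-1)$-form
\[\Theta=\kappa'(\sigma_1)\,d\sigma_1\wedge d^c\sigma_1\wedge\bigwedge_{i=2}^rdd^c\kappa(\sigma_i)\wedge\omega^{n-r-1}.\]
If $\widehat\kappa$ is a primitive of $\kappa$, then
\begin{equation}\label{eq:key}
\kappa'(\sigma)\,d\sigma\wedge d^c\sigma=dd^c\widehat\kappa(\sigma)-\kappa(\sigma)\,dd^c\sigma .
\end{equation}
Therefore
\[-dd^c\Theta=\alpha_1\wedge\bigwedge_{i=1}^rdd^c\kappa(\sigma_i)\wedge\omega^{n-r-1}=:\mu\ge0 .\]

Let $\chi$ be a cutoff function of $\sum\sigma_i$, equal to $1$ below $\delta/4$ and to $0$ above $\delta/2$. Then $\chi\Theta$ has compact support. Where the supports of $d\chi$ and $\Theta$ meet, one $\sigma_i$ is at least $\delta/4r$ and all are at least $-\delta'$. So $\Phi<c$ there if $\delta'$ is small. For $u\in\cP$, the function $u^+=\max(u,0)$ vanishes near this set and satisfies $dd^cu^+\ge-\eta$. Hence
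\[\int u^+\chi\,\mu=-\int u^+\,dd^c(\chi\Theta)=-\int dd^cu^+\wedge\chi\Theta\le\int\eta\wedge\chi\Theta ,\]
and the last integral is independent of $u$.

Near $\pi^{-1}(p)$, the form $\mu$ dominates a positive multiple of the real analytic form
\[\alpha_1^2\wedge\alpha_2\wedge\dots\wedge\alpha_r\wedge\omega^{n-r-1}.\]
At a general point we have $\omega>0$, and Proposition \ref{rank} gives $\rk\sum_{j\in J}\alpha_j\ge|J|+1$ for every nonempty $J$. Write each $\alpha_j$ as a sum of squares of linear forms. By Rado's theorem on independent transversals \cite{Rado}, we can choose two of these forms from $\alpha_1$ and one from each other $\alpha_j$ so that all $r+1$ are independent. Thus the displayed form is generically nonzero, and Lemma \ref{mean} applies.
\end{proof}

\subsection{The faces in rank two}

\begin{prop}\label{face}
Assume (b) with $r=2$. For almost every $t\in(\tau,\tau+1)$, the level set $\{b_1=t\}\subset X$ contains no germ of a complex hypersurface at a point where $b_Q<\tau+\frac18$ for all $Q$ of type $2$. The same holds with the two types exchanged.
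\end{prop}

\begin{proof}
Work in the preimage of $U_1$ in $X$. Let $B$ be the maximum of the $b_Q$ of type $2$, so that $B=b_2$ where $B>\tau-1$. Let $\Sigma$ be the union of the three loci where $\omega$ is degenerate, where $\rk\alpha_1\le1$, and where $\alpha_2$ is defined and $\rk(\alpha_1+\alpha_2)\le2$. Since $n\ge3$, Proposition \ref{rank} shows that $\Sigma$ has measure zero.

\medskip\noindent\emph{Step 1. A holomorphic first integral.}
Let $\cH$ be the set of points $x$ with $db_1\ne0$ at which the level set of $b_1$ contains a germ of a complex hypersurface. Such a germ must be the Segre variety $S_x$ of $b_1$ at $x$, which is smooth and depends real analytically on $x$. So $\cH$ is real analytic in $\{db_1\ne0\}$. It has empty interior, because $\cH\subset\Sigma$.

Locally, $\cH$ is the union of the $S_y$ for $y$ in its intersection with a transverse disc, and that intersection has real dimension at most one. We discard the critical values of $b_1$ and countably many further values. For each remaining $t$, these intersections are smooth arcs near the level $t$, with $b_1$ as a coordinate.

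For such $t$, the set $\cH_t=\cH\cap\{b_1=t\}$ is a closed complex hypersurface, and near it $\cH$ is a real analytic Levi flat hypersurface. The function $b_1|_\cH$ is real analytic and constant on the complex leaves. It therefore extends uniquely to a holomorphic function $w$ near $\cH_t$, with $dw\ne0$ and $w^{-1}(t)=\cH_t$.

Suppose that $\cH_t$ meets $\{B<\tau+\frac18\}$. The set $\cH_t\cap\{B\le\tau+\frac34\}$ is compact. Let $X_a$ be the part of $w^{-1}(a)$ in a small neighborhood of it where $B<\tau+\frac34$. For all complex $a$ near $t$, the manifold $X_a$ meets $\{B<\tau+\frac14\}$, and $X_a\cap\{B\le\tau+\frac12\}$ is compact. We will show that each $X_a$ has a nonempty open subset contained in $\Sigma$. This contradicts Fubini's theorem.

\medskip\noindent\emph{Step 2. The fibers.}
Let $m$ be the minimum of $b_1$ on $X_a\cap\{B\le\tau+\frac14\}$. The function $u=\max(m-b_1,0)$ is psh on $X_a$. If it vanishes on $\{B<\tau+\frac12\}$, then $-b_1$ has a local maximum on $X_a$. It is then constant on an open subset of $X_a$, where $\rk\alpha_1\le1$.

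Otherwise $O=\{u>0,\ B<\tau+\frac12\}$ is nonempty. Put $\sigma=\tau+\frac12-b_2$. Let $\kappa$ be smooth and zero on $(-\infty,0]$, with $\kappa',\kappa''>0$ elsewhere, and let
\[\Theta=\kappa'(\sigma)\,d\sigma\wedge d^c\sigma\wedge\omega^{n-3}.\]
On $X_a$, the supports of $u$ and $\Theta$ have compact intersection. By \eqref{eq:key},
\[0\le\int_{X_a}dd^cu\wedge\Theta=-\int_{X_a}u\,dd^c\kappa(\sigma)\wedge\alpha_2\wedge\omega^{n-3}\le0 .\]
Both integrands therefore vanish, and on $O$ we get
\[(\alpha_1+\alpha_2)\wedge d\sigma\wedge d^c\sigma\wedge\omega^{n-3}=0 .\]
At points of $O$ where $d\sigma|_{X_a}\ne0$ and $\omega>0$, the form $\alpha_1+\alpha_2$ vanishes on $\ker dw\cap\ker\partial\sigma$, so its rank is at most two. Thus $O\cap\{d\sigma|_{X_a}\ne0\}\subset\Sigma$.

If this last set is empty, then $b_2$ is constant on a component of $X_a$ meeting $O$. That component is compact, so $b_1$ is constant on it, and it lies in $\Sigma$.
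\end{proof}

\begin{proof}[Proof of Theorem \ref{concave}]
In case (a), take $\tau$ so large that $b<\tau$ at every degenerate point, and apply Proposition \ref{local}. In case (b) with $r=1$, apply Proposition \ref{corner}.

In case (b) with $r=2$, choose $t$ as in Proposition \ref{face} for both types, and put $c=f(t-\tau)$. Proposition \ref{corner} handles the points with two active parabolics. If only $Q$ is active at $p$, then $b_Q(p)=t$, and $b_Q=t$ on the germ of $\widetilde Y\cap N_Q(p)$ at $p$. If this germ had dimension at least $n-1$, its preimage in $X$ would contradict Proposition \ref{face}. So Proposition \ref{local} applies.
\end{proof}

\section{Algebraization}\label{sec:alg}

In this section we assume only that every point of $K$ is absorbed, and we deduce both conclusions of Theorem \ref{main}.

\subsection{Meromorphic functions}\label{sec:functions}

\begin{lemma}\label{count}
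There is a constant $C$ such that $h^0(X,A)\le C(1+a)^n$ for every $a\ge0$ and every line bundle $A$ with a smooth metric of curvature at most $a\eta$ on $W$.
\end{lemma}

\begin{proof}
Choose finitely many coordinate unit balls in $W$ on which $\cP$ is uniformly bounded above, and whose concentric halves cover $\pi^{-1}(K)$. Let $s\ne0$ be a section, normalized to have maximum norm $1$ on $\pi^{-1}(K)$. Then $(1+a)^{-1}\log|s|^2\in\cP$. If $s$ vanishes to order $\nu$ at all the centers, the Schwarz lemma gives $0\le C'(1+a)-\nu\log4$. So a section is determined by its jets of order $O(1+a)$ at the centers.
\end{proof}

To produce sections we need a complete metric. We use Grauert's construction with bounded potentials.

\begin{lemma}\label{complete}
If $Y_1\subsetneq Y$ is a closed analytic subset containing the singular locus, then $Y\smallsetminus Y_1$ has a complete K\"ahler metric.
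\end{lemma}

\begin{proof}
Take a locally finite cover by small ambient balls. On the $j$th ball let $u_j=\log\sum|h_l|^2<-e^2$, where the $h_l$ define $Y_1$. Put $\varphi_j=1/\log(-u_j)$ and $\psi_j=\log\log(-u_j)$. Then $\varphi_j$ is bounded, and differentiation gives
\[dd^c\varphi_j\ge d\psi_j\wedge d^c\psi_j\ge d\varphi_j\wedge d^c\varphi_j .\]
Choose cutoff functions $\chi_j$ supported in the balls, with no common zero on $Y$. By Cauchy--Schwarz,
\[dd^c(\chi_j^2\varphi_j)\ge\tfrac12\chi_j^2\,dd^c\varphi_j-C_j\omega .\]
For small $\epsilon_j>0$, the form $\omega+\sum\epsilon_jdd^c(\chi_j^2\varphi_j)$ dominates
\[\tfrac12\Bigl(\omega+\sum\epsilon_j\chi_j^2\,d\psi_j\wedge d^c\psi_j\Bigr).\]
This metric is complete, since $Y$ is closed, $\omega|_Y$ comes from an invariant metric, and $\psi_j\to\infty$ along $Y_1$.
\end{proof}

We can now use the following theorem \cite[Th\'eor\`eme 4.1]{Dem}. Let $(M,\omega')$ be a K\"ahler $n$-fold admitting some complete K\"ahler metric, and let $E$ have Nakano curvature at least $\omega'$. Then every $\bar\partial$-closed $E$-valued $L^2$ form $\xi$ of type $(n,1)$ equals $\bar\partial\zeta$ with $\|\zeta\|\le C\|\xi\|$, for an absolute constant $C$.

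By homogeneity, the curvature of each $F^a$ on $Y_\reg$ is bounded in terms of $\omega$. Apply the theorem with weights having logarithmic poles at finitely many given points of $Y_\reg$. For large $m$, we obtain $L^2$ holomorphic sections of $K_X\otimes L^m$ and $K_X\otimes F^a\otimes L^m$ with prescribed $1$-jets at these points. Being $L^2$ forms of top degree, they extend to $X$. Taking quotients, we find that:
\begin{itemize}
\item the field $\cM(X)$ of meromorphic functions gives local coordinates at each point of $Y_\reg$, and any two such points are separated by a function holomorphic at both;
\item the bundle associated to $\fg$ has a meromorphic frame on $X$ adapted to $F^\bullet$.
\end{itemize}

\begin{prop}\label{model}
There is a smooth quasi-projective variety $Z\subset\PP^N$ with $\C(Z)=\cM(X)$, and an open set $X^\circ\subset Y_\reg$ whose complement in $X$ is a proper analytic subset, such that:
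\begin{enumerate}
\item the natural meromorphic map $\Pi:X\dashrightarrow Z$ is an open embedding on $X^\circ$;
\item the filtered flat bundle on $X^\circ$ is the restriction of an algebraic one on $Z$;
\item $\int_{X^\circ}(\omega+\omega_\FS)^n<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f_1,\dots,f_n\in\cM(X)$ be coordinates at a point. Write them as quotients, with a common denominator, of sections of a line bundle $A$ of curvature at most $a\eta$ on $W$. Any $h\in\cM(X)$ is a quotient of sections of some line bundle $A'$. The monomials of degree at most $d$ in $h$ and at most $m$ in the $f_i$ give at least $(d+1)m^n/n!$ sections of $A^m\otimes A'^d$. If $d+1>n!\,Ca^n$, then Lemma \ref{count} shows that they are dependent for large $m$. So every $h$ has degree at most $d$ over $\C(f_1,\dots,f_n)$, with $d$ independent of $h$. Hence $\cM(X)$ is a finite extension of this field.

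Let $Z$ be a smooth model. In the adapted frame, the entries of the connection matrix are combinations of the $df_i$ with coefficients in $\cM(X)$. They are thus rational forms on $Z$, and we shrink $Z$ so that they are regular. Remove divisors from $X$ so that the frame is a holomorphic basis and $\Pi$ is a local isomorphism to $Z$. This gives (2).

If $\Pi(x)=\Pi(x')$, then any element of $\cM(X)=\C(Z)$ holomorphic at both points takes the same value at them. So $x=x'$, which proves (1).

For (3), let $A$ now be a line bundle whose sections $s_i$ define $\Pi$, and remove their common zeros from $X^\circ$. Give $A$ the metric $1/\sum|s_i|^2$. Then $L\otimes A$ has curvature $\omega'=\omega+\omega_\FS$ on $X^\circ$. The $L^2$ sections of $K_X\otimes(L\otimes A)^m$ extend to $X$, so they form a space of dimension $O(m^n)$ by Lemma \ref{count}. This dimension is the integral of the Bergman volume form $\mathcal B_m$.

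At $x\in X^\circ$, choose coordinates and a frame $e$ of $L\otimes A$ with weight $|z|^2+O(|z|^3)$. A fixed cutoff of $dz\otimes e^m$ has squared norm at most $C_nm^{-n}$ for large $m$, and its $\bar\partial$ is exponentially small. Solving $\bar\partial$ with an additional weight equal to $|z|^{-2n}$ near $x$ corrects it to a holomorphic section with the same value at $x$. Hence $\liminf m^{-n}\mathcal B_m\ge c_n\omega'^n$ pointwise, with $c_n>0$ depending only on $n$. Fatou's lemma gives (3).
\end{proof}

\subsection{Continuation of the period map}
So far $\Pi(X^\circ)$ is only open in the euclidean topology.

\begin{prop}\label{continue}
The inclusion $X^\circ\to Y$ extends to a horizontal holomorphic map $Z\to Y$.
\end{prop}

\begin{proof}
Let $\pr:\widetilde Z\to Z$ be the universal cover. The filtered flat bundle gives a holomorphic map $\mathcal F$ from $\widetilde Z$ to a flag variety. We normalize it to lift the period map on one component of $\pr^{-1}(X^\circ)$. By analytic continuation, $\mathcal F$ is horizontal and takes values in $\check\Omega$. Let $\cU$ be the component of $\mathcal F^{-1}(\Omega)$ containing the chosen one.

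The induced map $q:\cU\to\Gamma\backslash\Omega$ lands in $Y$, because $Y$ is closed and analytic. Also $\Pi\circ q=\pr$ off the proper analytic subset $q^{-1}(Y\smallsetminus X^\circ)$. If $\cU=\widetilde Z$, this identity shows that $q$ descends to $Z$, and we are done.

Suppose instead that $\partial\cU\neq\emptyset$, and let $B$ be a small ball meeting it. The same identity and Proposition \ref{model}(3) give
\begin{equation}\label{eq:finite}
\int_{\cU\cap B}\omega\wedge\omega_\FS^{n-1}<\infty .
\end{equation}
Let $D$ be the product of the determinants of the flat hermitian form on the bundles $F^a$, computed in holomorphic frames over $B$. It is real analytic on $B$, and $\omega=-dd^c\log|D|$ on $\cU\cap B$.

Where $D\ne0$ we have $F^0\oplus\overline{F^1}=\fg_\C$, so the $\G(\R)^+$-orbit of the flag is open in $\check\Omega$. Such a flag cannot lie on the boundary of $\Omega$. Hence $D=0$ on $\partial\cU$, and $\cU\cap B$ is a union of components of $\{D\ne0\}$. In particular, $\partial\cU\cap B$ is subanalytic.

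If it has real dimension $2n-1$, then near a general point $D$ is a unit times $t^e$, with $e\ge1$, where $t$ is a real coordinate and $\cU\supset\{t>0\}$. The trace of $\omega$ is then bounded below by a positive multiple of $t^{-2}$, contradicting \eqref{eq:finite}.

Otherwise $\partial\cU$ does not disconnect $B$, so $B\smallsetminus\partial\cU\subset\cU$. A general small complex disc through a smooth point $z$ of $\partial\cU$ meets $\partial\cU$ only at $z$. A horizontal map from a punctured disc to $\Omega$ extends to a map from the disc to $\Omega$ \cite[Theorem 9.5]{Gr}. Thus $\mathcal F(z)\in\Omega$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{concave} and Proposition \ref{continue}, $Y$ is the closure of the image of a period map on the algebraic variety $Z$. By \cite[Theorem 1.1]{BBT}, this closure is quasi-projective, $L$ is ample on it, and the map $Z\to Y$ is algebraic. The map is generically injective, hence birational. So $\cM(X)=\C(Z)=\C(Y)$.
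\end{proof}

\section{Applications}\label{sec:app}

\subsection{Families of abelian varieties}

\begin{proof}[Proof of Corollary \ref{siegel}]
Here $r=g$ and every subvariety is horizontal. Period images are algebraic subvarieties, by Borel's theorem \cite{BorelExt} that holomorphic maps from algebraic varieties to such quotients are algebraic. So Theorem \ref{main}(a) provides a degenerate point, and hence a smooth germ of codimension at most $k=k(P)$ in $Y$ lying in some $N_P(x)$.

The group $P$ stabilizes a rational isotropic subspace $S$ of dimension at least $k$. Along the germ the Higgs field lies in $\fp_\C$, so it maps $S_\C$ into $S_\C\cap H^{0,1}$. This intersection is zero, since $S$ is isotropic and the polarization is definite on $H^{0,1}$. Thus the Hodge components of the vectors of $S$ are flat. They span a constant real summand of rank $2\dim S$.
\end{proof}

\subsection{GAGA}

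\begin{proof}[Proof of Corollary \ref{gaga}]
Let $h:Y\to T$ be holomorphic. We may replace $T$ by the Zariski closure of the image. Rational functions on $T$ then pull back to meromorphic functions on $Y$, which are rational by Theorem \ref{main}. So $h$ agrees with a rational map, and its graph is algebraic. The projection from the graph to $Y$ is algebraic and is an analytic isomorphism, hence an isomorphism. For sections and subbundles, apply this to maps into the total space and into a Grassmann bundle.
\end{proof}

\subsection{Stein subvarieties}

\begin{proof}[Proof of Theorem \ref{stein}]
We may assume that $Y$ is irreducible, and that $r\ge1$, since otherwise $Y$ is compact. Suppose $n>r$, and let $\varphi$ be a smooth strictly psh function on $Y$. Since $\Phi$ vanishes somewhere on $Y$, for large $\Lambda$ the function $\varphi-\Lambda\Phi$ attains its maximum over $Y\cap\{\Phi\le1\}$ at a point $p$ with $\Phi(p)<1$.

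At most $r<n$ parabolics are active at $p$. So there is a nonconstant germ of a curve $\gamma$ in $Y$ through $p$ on which all the corresponding $g_{Q,p}$ vanish. Lemma \ref{curve} and maximality give
\[\varphi(\gamma(z))\le\varphi(p)+O(|z|^N)\qquad\text{for all }N.\]
But by strict plurisubharmonicity, the mean of $\varphi\circ\gamma$ over $|z|=\epsilon$ is at least $\varphi(p)+c'\epsilon^{2e}$, where $e$ is the multiplicity of $\gamma$ and $c'>0$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} A. Andreotti, \emph{Th\'eor\`emes de d\'ependance alg\'ebrique sur les espaces complexes pseudo-concaves}, Bull. Soc. Math. France 91 (1963), 1--38.

\bibitem{AG} A. Andreotti and H. Grauert, \emph{Algebraische K\"orper von automorphen Funktionen}, Nachr. Akad. Wiss. G\"ottingen (1961), 39--48.

\bibitem{BBT} B. Bakker, Y. Brunebarbe and J. Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. 232 (2023), 163--228.

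\bibitem{BFMT} B. Bakker, S. Filipazzi, M. Mauri and J. Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture of Prokhorov and Shokurov}, arXiv:2508.19215.

\bibitem{Bishop} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. 11 (1964), 289--304.

\bibitem{BorelAG} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem{BorelPC} A. Borel, \emph{Pseudo-concavit\'e et groupes arithm\'etiques}, in Essays on Topology and Related Topics, Springer, 1970, 70--84.

\bibitem{BorelExt} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972), 543--560.

\bibitem{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 457--511.

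\bibitem{DF} K. Diederich and J. E. Forn{\ae}ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. 107 (1978), 371--384.

\bibitem{FS} C. Fefferman and E. M. Stein, \emph{$H^p$ spaces of several variables}, Acta Math. 129 (1972), 137--193.

\bibitem{Gr} P. Griffiths, \emph{Periods of integrals on algebraic manifolds, III}, Publ. Math. IH\'ES 38 (1970), 125--180.

\bibitem{GMST} S. Grushevsky, G. Mondello, R. Salvati Manni and J. Tsimerman, \emph{Compact subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.

\bibitem{Leu} E. Leuzinger, \emph{An exhaustion of locally symmetric spaces by compact submanifolds with corners}, Invent. Math. 121 (1995), 389--410.

\bibitem{LS} K. Liu and Y. Shen, \emph{Algebraicity, Hodge gradings, and the geometry of period images}, arXiv:2611.04471.

\bibitem{NT} A. Nadel and H. Tsuji, \emph{Compactification of complete K\"ahler manifolds of negative Ricci curvature}, J. Differential Geom. 28 (1988), 503--512.

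\bibitem{PS} Y. Peterzil and S. Starchenko, \emph{Complex analytic geometry and analytic-geometric categories}, J. Reine Angew. Math. 626 (2009), 39--74.

\bibitem{Rado} R. Rado, \emph{A theorem on independence relations}, Quart. J. Math. 13 (1942), 83--89.

\bibitem{SY} Y.-T. Siu and S.-T. Yau, \emph{Compactification of negatively curved complete K\"ahler manifolds of finite volume}, in Seminar on Differential Geometry, Ann. of Math. Stud. 102, 1982, 363--380.

\bibitem{Som} A. J. Sommese, \emph{On the rationality of the period mapping}, Ann. Scuola Norm. Sup. Pisa 5 (1978), 683--717.

\bibitem{Wahl} J. Wahl, \emph{A cohomological characterization of $\PP^n$}, Invent. Math. 72 (1983), 315--322.

\end{thebibliography}

\end{document}
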